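\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\usepackage[margin=0.9in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\II}{II}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Logarithmic Schr\"odinger equation on convex domains]{Uniqueness and Sharp Fundamental Gap for the Logarithmic Schr\"odinger Equation on Convex Domains}
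\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Andrews and Clutterbuck derived the fundamental gap conjecture from a super log-concavity of the first eigenfunction. We carry this scheme over to the superlinear equation $-\Delta u+Vu=\kappa u\log u^2$. For every convex domain in $\R^n$, every convex potential bounded below and every $\kappa>0$, we show that all positive Dirichlet solutions satisfy $\nabla^2\log u\le-\kappa\id$. It follows that the positive solution is unique and nondegenerate up to the translations preserving the problem. No symmetry or minimality is assumed, and the dimension is arbitrary. On a domain of diameter $D$, the gap of the linearized operator is at least that of a $1$-dimensional model, and this is sharp for all $\kappa$ and $D$. We also prove a Brunn--Minkowski inequality for Perelman's entropy of convex domains.
\end{abstract}
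\maketitle

\section{Introduction}

For a Schr\"odinger operator on a domain $\Omega\subset\R^n$ with Dirichlet eigenvalues $\lambda_1<\lambda_2\le\cdots$, the difference $\lambda_2-\lambda_1$ is called the fundamental gap. Suppose that the domain and the potential are convex, and let $D$ be the diameter. The log-concavity of the first eigenfunction \cite{BL} gives a lower bound of order $D^{-2}$ \cite{SWYY}. Andrews and Clutterbuck \cite{AC} reached the sharp bound $3\pi^2/D^2$ by comparing the concavity of the eigenfunction with that of a $1$-dimensional model. Seto, Wang and Wei \cite{SWW} extended the method to the sphere, see also \cite{HW,DSW}. In hyperbolic space there is no such bound \cite{BCNSWW}. For recent work on $\mathbb{CP}^n$ and on the $p$-Laplacian see \cite{Cho,CH}.

A gap estimate also lies behind a classical question on superlinear equations. A positive solution of $-\Delta u=u\,g(\log u)$ is the first eigenfunction of $-\Delta-g(\log u)$, and the linearized operator is obtained by subtracting $g'(\log u)$. So the solution is nondegenerate with Morse index one when the gap beats the strength $g'$ of the nonlinearity. The question whether positive solutions on a convex domain are unique goes back to \cite{GNN,Kawohl,Dancer}, for $-\Delta u=u^p$. The classical results concern balls, planar domains \cite{Lin,DGP}, or perturbative ranges of $p$. The bound $3\pi^2/D^2$ does not help on long domains, where it is much smaller than $g'$.

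In this paper we answer the question in all dimensions for constant $g'$, that is, for the logarithmic Schr\"odinger equation \cite{BM}
\begin{equation}\label{eq}
-\Delta u+Vu=\kappa\,u\log u^2\quad\text{in }\Omega,\qquad\kappa>0.
\end{equation}
This is the equation for the extremals of the logarithmic Sobolev inequality \cite{Rothaus} and of Perelman's entropy \cite{Perelman}. For $\Omega=\R^n$ and $V=0$, uniqueness up to translation is known by radial symmetry and ODE methods \cite{AMS,Troy}. On bounded convex domains, Gallo, Mosconi and Squassina \cite{GMS} constructed one log-concave solution, extending the work of Lee and V\'azquez \cite{LV} on the power case.

Throughout, $\Omega\subset\R^n$ is a convex open set, possibly unbounded, and $V:\Omega\to\R$ is convex and bounded below. A \emph{positive solution} is a function $u\in C^2(\Omega)$, $u>0$, which satisfies \eqref{eq} and tends to $0$ at $\dd\Omega$ and at infinity. The translations preserving the problem form the subspace
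\[
E=\{a\in\R^n:\ x+ta\in\Omega\text{ and }V(x+ta)=V(x)\text{ for all }x\in\Omega,\ t\in\R\}.
\]
We call $(\Omega,V)$ \emph{confining} if the sets $\{x\in\Omega\cap E^\perp:V(x)\le c\}$ are bounded. If $\Omega$ is bounded, this always holds and $E=\{0\}$.

A positive solution $u$ is the first Dirichlet eigenfunction, with eigenvalue $0$, of
\[
H_u=-\Delta+V-\kappa\log u^2.
\]
We write $\Gamma(u)$ for the fundamental gap of $H_u$. The linearization of \eqref{eq} at $u$ is $H_u-2\kappa$. Our first main result is the following.

\begin{theorem}\label{main1}
Equation \eqref{eq} has a positive solution if and only if $(\Omega,V)$ is confining. The solution $u$ is unique up to translation by $E$. The linearized operator $H_u-2\kappa$ has exactly one negative eigenvalue, and its kernel is $\{\dd_au:a\in E\}$.

In particular, on every bounded convex domain there is exactly one positive solution, and it is nondegenerate.
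\end{theorem}

Let $\bar u$ be the positive solution on $(-\frac D2,\frac D2)$ with $V=0$, and put $\bar\Gamma(D,\kappa)=\Gamma(\bar u)$.

\begin{theorem}\label{main2}
Let $\Omega$ have diameter $D<\infty$ and let $u$ be the positive solution. Then
\begin{equation}\label{gap}
\Gamma(u)\ge\bar\Gamma(D,\kappa)\ge\max\Big\{\frac{3\pi^2}{D^2},\ 2\kappa+\frac8{D^2}\,e^{-1-\kappa D^2/4}\Big\}.
\end{equation}
The first inequality is sharp for every $n$, $D$ and $\kappa$.
\end{theorem}

Both theorems rest on the following super log-concavity.

\begin{theorem}\label{logcon}
Every positive solution satisfies
\begin{equation}\label{hess}
\nabla^2\log u\le-\kappa\id.
\end{equation}
If $\Omega$ has diameter $D<\infty$, then for all $x\ne y$ in $\Omega$,
\begin{equation}\label{twopoint}
\Big\langle\nabla\log u(y)-\nabla\log u(x),\frac{y-x}{|y-x|}\Big\rangle\le2(\log\bar u)'\Big(\frac{|y-x|}2\Big).
\end{equation}
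\end{theorem}

The solution $e^{n/2-\kappa|x|^2/2}$ on $\R^n$ gives equality in \eqref{hess}. Even the log-concavity of all positive solutions appears to be new.

As an application, consider the energy
\[
\E(\psi)=\int_\Omega\big(|\nabla\psi|^2+V\psi^2-\kappa\psi^2\log\psi^2\big)
\]
on $\mathcal H=\{\psi\in H^1_0(\Omega):\int(|V|+|x|)\psi^2<\infty\}$, and let $e(\Omega,V)$ be its infimum over $\|\psi\|_2=1$. Up to normalization, $e(\Omega,0)$ is Perelman's entropy of $\Omega$ at scale $1/(4\kappa)$. We will see that $e(\Omega,V)=\kappa\log\|u\|_2^2$.

\begin{theorem}\label{BM}
Let $\Omega_0,\Omega_1$ be bounded convex domains and $\Omega_t=(1-t)\Omega_0+t\Omega_1$, $0<t<1$. Then
\[
e(\Omega_t,0)\le(1-t)\,e(\Omega_0,0)+t\,e(\Omega_1,0).
\]
\end{theorem}

The case $\kappa=0$ is the Brunn--Minkowski inequality for $\lambda_1$ \cite{BL}. See \cite{Colesanti} for sublinear equations.

\begin{remark}
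We do not settle the power case $-\Delta u=u^p$, and we do not treat curved spaces. The proofs use that $\log u$ enters \eqref{eq} linearly.
\end{remark}

We do not run a maximum principle on a given solution. Instead we add $\eps|x|^2$ to the potential and construct one strongly log-concave solution of the new problem, by iterating a theorem of Brascamp and Lieb. A Bochner inequality for the quotient of the two solutions then shows that the Hessians of their logarithms become close as $\eps\to0$. The Bochner argument is related to the rigidity arguments of \cite{BE,BVV}. The idea of using the derivatives of a solution as test functions appears in \cite{Klartag,BK}, and in Sun's recent work on Payne's nodal conjecture \cite{Sun}.

The paper is organized as follows. In \S2 we solve the $1$-dimensional model. In \S3 we prove \eqref{hess}, existence and uniqueness. In \S4 we prove the gap comparison and complete the proofs of Theorems \ref{main1}--\ref{logcon}. Theorem \ref{BM} is proved in \S5.

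\section{The 1-dimensional model}

With $u=e^{-f}$, equation \eqref{eq} becomes
\begin{equation}\label{feq}
|\nabla f|^2=\Delta f+V+2\kappa f.
\end{equation}
On an interval with $V=0$ it can be integrated.

\begin{lemma}\label{model}
There is exactly one positive solution $\bar u=e^{-\bar f}$ on $(-\frac D2,\frac D2)$ with $V=0$. It is even, and $\bar f''\ge\bar f''(0)=\kappa+\delta$, where $\delta=\delta(D,\kappa)>0$ is determined by
\begin{equation}\label{period}
\frac D2=\int_0^\infty\frac{dy}{\sqrt{\delta(e^{2y}-1)+2\kappa y}}.
\end{equation}
Moreover $\delta\ge4D^{-2}e^{-1-\kappa D^2/4}$, and $\bar\Gamma(D,\kappa)$ is continuous in $D$.
\end{lemma}

\begin{proof}
The quantity $C=(\bar u')^2+\kappa\bar u^2(\log\bar u^2-1)$ is constant, and $C\ge0$ by the boundary condition. If $C=0$, then $\bar u$ cannot reach $0$ in finite time. So $C>0$, and $\bar u$ has only one critical value, which is its maximum. Hence $\bar u$ is even and decreasing for $s>0$. Put $\delta=C/\bar u(0)^2$ and $y=\bar f-\bar f(0)$. Then $\log\bar u(0)^2=1+\delta/\kappa$, and
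\begin{equation}\label{yeq}
(y')^2=\delta(e^{2y}-1)+2\kappa y,\qquad y''=\kappa+\delta e^{2y}.
\end{equation}
This gives \eqref{period}. The integral in \eqref{period} decreases continuously from $\infty$ to $0$ as $\delta$ runs over $(0,\infty)$, so the solution exists and is unique.

For $0<y\le Y$ we have $e^{2y}-1\le2ye^{2Y}$. Hence $D/2\ge\sqrt{2Y/(\delta e^{2Y}+\kappa)}$. The choice $Y=\frac12+\frac{\kappa D^2}8$ gives the bound on $\delta$.

Finally, $\delta$ is continuous in $D$, and \eqref{yeq} gives $\frac D2-|s|\le\frac\pi{2\sqrt\delta}e^{-y(s)}$. So after rescaling to a fixed interval, the potential $2\kappa\bar f$ depends continuously on $D$ in $L^1$. The eigenvalues are therefore continuous in $D$.
\end{proof}

\section{Log-concavity of positive solutions}

Since $V$ is locally Lipschitz, positive solutions are in $C^{2,\alpha}_{loc}$. We write $\langle x\rangle=(1+|x|^2)^{1/2}$ and start with two elementary estimates.

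\begin{lemma}\label{decay}
A positive solution $u$ belongs to $H_0^1(\Omega)$, and for every $m$,
\[
\int\langle x\rangle^m\big(|\nabla u|^2+|V|u^2+u^2+u^2\log^2u\big)<\infty.
\]
\end{lemma}

\begin{proof}
Outside a large ball we have $V-\kappa\log u^2\ge1$, so $\Delta u\ge u$ there. The maximum principle gives $u\le Ce^{-|x|}$, which controls the last two terms. Now test \eqref{eq} with $\langle x\rangle^m(u-t)_+$, which has compact support in $\Omega$. This gives
\[
\tfrac12\int_{\{u>t\}}\langle x\rangle^m|\nabla u|^2+\int\langle x\rangle^m(V-\inf V)\,u\,(u-t)_+\le C
\]
with $C$ independent of $t$. Let $t\to0$.
\end{proof}

\begin{lemma}\label{hardy}
If $f\in C^2(\Omega)$ satisfies $|\nabla f|^2=\Delta f+W$, then for every Lipschitz $\zeta$ with compact support in $\Omega$,
\[
\int\zeta^2|\nabla f|^2\le4\int|\nabla\zeta|^2+2\int W\zeta^2.
\]
\end{lemma}

\begin{proof}
We have $\int\zeta^2\Delta f=-2\int\zeta\langle\nabla\zeta,\nabla f\rangle\le\frac12\int\zeta^2|\nabla f|^2+2\int|\nabla\zeta|^2$.
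\end{proof}

\subsection{Preservation of strong log-concavity}

We use the following form of \cite[Theorem 6.1]{BL}. The case of a convex domain follows from the case of $\R^n$ by monotone approximation of the potential.

\begin{theorem}[Brascamp--Lieb]\label{BLthm}
Let $a>0$ and let $W-a^2|x|^2$ be convex on $\Omega$. If $e^{-f}$ is the first Dirichlet eigenfunction of $-\Delta+W$, then $f-\frac a2|x|^2$ is convex.
\end{theorem}

\begin{proposition}\label{iter}
Suppose that $V$ has bounded sublevel sets and that $V-\eps|x|^2$ is convex, where $\eps\ge0$. Let $a\ge\kappa$ solve $a^2-\kappa a=\eps$. Let $\phi_0=c\,e^{-a|x|^2/2}$ on $\Omega$, and let $\phi_{j+1}>0$ be the first Dirichlet eigenfunction of
\[
-\Delta+V-\kappa\log\phi_j^2,
\]
all normalized in $L^2(\Omega)$. Then a subsequence of $\phi_j$ converges in $C^2_{loc}$ to a multiple of a positive solution $u$ of \eqref{eq}, and $\nabla^2\log u\le-a\id$.
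\end{proposition}

\begin{proof}
Write $\phi_j=e^{-f_j}$. If $f_j-\frac a2|x|^2$ is convex, then so is $V+2\kappa f_j-a^2|x|^2$, because $\eps+\kappa a=a^2$. By Theorem \ref{BLthm} and induction, $\nabla^2f_j\ge a\id$ for all $j$.

Let $\ell_{j+1}$ be the eigenvalue of $\phi_{j+1}$. For $j\ge1$, using $\phi_j$ as a test function gives
\[
\E(\phi_j)\ge\ell_{j+1}=\E(\phi_{j+1})+\kappa\int\phi_{j+1}^2\log\frac{\phi_{j+1}^2}{\phi_j^2}\ge\E(\phi_{j+1})+\kappa\|\phi_{j+1}-\phi_j\|_2^2.
\]
The last step uses $-\log s\ge1-s$. Since $V$ is convex with bounded sublevel sets, $V\ge c|x|-C$ with $c>0$. So the logarithmic Sobolev inequality gives
\[
\E(\psi)\ge\tfrac12\int|\nabla\psi|^2+c\int|x|\psi^2-C\qquad\text{when }\|\psi\|_2=1.
\]
Hence $\ell_j$ and $\int(|\nabla\phi_j|^2+|x|\phi_j^2)$ are bounded, and $\|\phi_{j+1}-\phi_j\|_2\to0$.

Next we bound $f_j$ locally. The moment bound shows that the barycenters $b_j=\int x\phi_j^2$ are bounded. By Jensen's inequality, comparing with $e^{-|x|}$, it also gives $\int f_j\phi_j^2\le C$. Integrating $f_j(x)\le f_j(y)+\langle\nabla f_j(x),x-y\rangle$ against $\phi_j^2(y)\,dy$, we get
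\begin{equation}\label{fupper}
f_j(x)\le C+|\nabla f_j(x)|\,|x-b_j|.
\end{equation}
Fix $\zeta\in C_c^\infty(\Omega)$ and let $A_j=\int\zeta^2|\nabla f_j|^2$. Lemma \ref{hardy} with $W=V+2\kappa f_j-\ell_{j+1}$, together with \eqref{fupper}, gives $A_{j+1}\le C(1+\sqrt{A_j})$. So $A_j$ is bounded. Being convex, the $f_j$ are then locally uniformly Lipschitz. They are locally bounded above by \eqref{fupper}, and locally bounded below because $\int e^{-2f_j}=1$. By Schauder estimates they are bounded in $C^{2,\alpha}_{loc}$.

Along a subsequence, $\ell_{j+1}\to\ell$, and both $\phi_j$ and $\phi_{j+1}$ converge in $C^2_{loc}$ to the same function $\phi>0$ in $H_0^1(\Omega)$. Then $u=e^{\ell/2\kappa}\phi$ solves \eqref{eq} and $\nabla^2\log u\le-a\id$. In particular $u$ is bounded and tends to $0$ at infinity. Since $u\in H^1_0$, $-\Delta u\le C$, and $\Omega$ has a supporting half-space at each boundary point, the usual barrier shows that $u\to0$ at $\dd\Omega$.
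\end{proof}

\subsection{A Bochner inequality for two solutions}

In this subsection $u=e^{-f}$ is a positive solution, for some potential, with $f$ convex. Put
\[
d\mu=u^2dx,\qquad L=\Delta-2\langle\nabla f,\nabla\,\cdot\,\rangle,
\]
and let $H^1(\mu)$ be the space of $w\in H^1_{loc}(\Omega)$ with $w,|\nabla w|\in L^2(\mu)$. The next lemma replaces all boundary regularity.

\begin{lemma}\label{bochner}
(i) Every $w\in H^1(\mu)$ is a limit in $H^1(\mu)$ of compactly supported functions $w_j$ with $|w_j|\le|w|$.

(ii) If $w\in H^1(\mu)\cap C^2(\Omega)$ and $Lw\in L^2(\mu)\cap C^{1,\alpha}_{loc}$, then
\[
\int\Big(|\nabla^2w|^2+2\nabla^2f(\nabla w,\nabla w)\Big)d\mu\le\int(Lw)^2d\mu.
\]
\end{lemma}

\begin{proof}
(i) The function $\eta_t=\min\{1,(u/t-1)_+\}$ has compact support, and
\[
\int|\nabla\eta_t|^2d\mu\le4\int_{\{t<u<2t\}}|\nabla u|^2\to0\qquad\text{as }t\to0.
\]
Truncate $w$ and multiply by $\eta_t$.

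(ii) Let $g=w-Lw$, and exhaust $\Omega$ by smooth convex domains $\Omega_j\Subset\Omega$. Let $w_j\in C^{3,\alpha}(\overline{\Omega_j})$ solve $w_j-Lw_j=g$ with the Neumann condition. The integrated Bochner (Reilly) formula reads
\begin{equation}\label{reilly}
\int_{\Omega_j}(Lw_j)^2d\mu=\int_{\Omega_j}\Big(|\nabla^2w_j|^2+2\nabla^2f(\nabla w_j,\nabla w_j)\Big)d\mu+\int_{\dd\Omega_j}\II(\nabla w_j,\nabla w_j)\,u^2,
\end{equation}
and the boundary term is nonnegative. We also have
\begin{equation}\label{energy}
\int_{\Omega_j}(w_j^2+|\nabla w_j|^2)\,d\mu=\int_{\Omega_j}g\,w_j\,d\mu.
\end{equation}
Extend $w_j$ and $\nabla w_j$ by zero. By \eqref{energy} they are bounded in $L^2(\mu)$. Any weak limit is a solution $w_\infty\in H^1(\mu)$ of $w_\infty-Lw_\infty=g$. By (i) we may test the equation for $w_\infty-w$ with $w_\infty-w$, so $w_\infty=w$. The right side of \eqref{energy} tends to $\int gw\,d\mu=\|w\|^2_{H^1(\mu)}$, so the convergence is strong. Hence the left side of \eqref{reilly}, which equals $\int_{\Omega_j}(w_j-g)^2d\mu$, tends to $\int(Lw)^2d\mu$. The claim follows by lower semicontinuity on compact subsets.
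\end{proof}

We now come to the main estimate. Nothing is assumed about the concavity of the second solution.

\begin{theorem}\label{key}
Let $U=\eps|x|^2$ with $\eps\ge0$. Let $u=e^{-f}$ be a positive solution for the potential $V+U$, with $f$ convex. Let $v$ be any positive solution for the potential $V$, and put $z=\log(v/u)$. Then $\int v^2|\nabla z|^2<\infty$, and
\begin{equation}\label{keyineq}
\int v^2\Big(|\nabla^2z|^2+2(\nabla^2f-\kappa\id)(\nabla z,\nabla z)\Big)\le\int v^2\langle\nabla U,\nabla z\rangle.
\end{equation}
\end{theorem}

\begin{proof}
Let $w=v/u=e^z$. Since $Lw/w=\Delta v/v-\Delta u/u$, we have
\begin{equation}\label{weq}
-Lw=qw,\qquad q=2\kappa z+U.
\end{equation}

\textbf{Step 1: integrability.} Fix $x_0\in\Omega$. The function $f$ is bounded below, and by convexity $f\le f(x_0)+|\nabla f||x-x_0|$. Apply Lemma \ref{hardy} with $W=V+U+2\kappa f$ and absorb the term containing $f$. This gives
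\[
\int\zeta^2|\nabla f|^2\le C\int\Big(|\nabla\zeta|^2+(|V|+\langle x\rangle^2)\zeta^2\Big).
\]
Take $\zeta=\langle x\rangle^m(v-t)_+$ and let $t\to0$. By Lemma \ref{decay},
\[
\int\langle x\rangle^{2m}v^2(|\nabla f|^2+f^2)<\infty\qquad\text{for every }m.
\]
Now $u\nabla w=\nabla v+v\nabla f$ and $z=\log v+f$. Therefore $\langle x\rangle^mw\in H^1(\mu)$ and $\langle x\rangle^mzw\in L^2(\mu)$ for every $m$. In particular $Lw\in L^2(\mu)$. By Lemma \ref{bochner}(i),
\begin{equation}\label{weak}
\int\langle\nabla w,\nabla\zeta\rangle\,d\mu=\int qw\zeta\,d\mu\qquad\text{for all }\zeta\in H^1(\mu).
\end{equation}

\textbf{Step 2: the upper bound for $\nabla^2w$.} For a bounded Lipschitz function $\tau$, take $\zeta=w\,\tau(z)$ in \eqref{weak}. This gives
\[
\int(\tau(z)+\tau'(z))|\nabla w|^2d\mu=\int q\,\tau(z)\,w^2d\mu.
\]
The choices $\tau(z)=\min\{z_\pm,N\}$ with $N\to\infty$ show that $\int|z||\nabla w|^2d\mu<\infty$. By dominated convergence the identity then holds for $\tau(z)=z$. Multiply it by $2\kappa$ and add \eqref{weak} with $\zeta=Uw$. We get
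\[
\int(Lw)^2d\mu=\int q^2w^2d\mu=\int\Big((q+2\kappa)|\nabla w|^2+w\langle\nabla U,\nabla w\rangle\Big)d\mu.
\]
So Lemma \ref{bochner}(ii) gives $\dd_iw\in H^1(\mu)$ and
\begin{equation}\label{upper}
\int\Big(|\nabla^2w|^2-q|\nabla w|^2+2(\nabla^2f-\kappa\id)(\nabla w,\nabla w)\Big)d\mu\le\int w\langle\nabla U,\nabla w\rangle\,d\mu.
\end{equation}

\textbf{Step 3: the lower bound.} Since $w$ is a positive solution of \eqref{weq}, every compactly supported $\zeta\in H^1(\mu)$ satisfies
\[
\int\big(|\nabla\zeta|^2-q\zeta^2\big)d\mu=\int w^2\Big|\nabla\frac\zeta w\Big|^2d\mu.
\]
By Lemma \ref{bochner}(i) and Fatou's lemma, the inequality $\ge$ holds for every $\zeta\in H^1(\mu)$ with $\int|q|\zeta^2d\mu<\infty$. Take $\zeta=\dd_iw$, so that $\zeta/w=\dd_iz$, and sum over $i$:
\[
\int\big(|\nabla^2w|^2-q|\nabla w|^2\big)d\mu\ge\int w^2|\nabla^2z|^2d\mu.
\]
Insert this in \eqref{upper}. Since $\nabla w=w\nabla z$ and $w^2d\mu=v^2dx$, we obtain \eqref{keyineq}.
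\end{proof}

\subsection{Applications}

\begin{proof}[Proof of \eqref{hess}]
Let $v$ be a positive solution and let $\eps>0$. Proposition \ref{iter} gives a positive solution $e^{-f_\eps}$ for $V+\eps|x|^2$ with $\nabla^2f_\eps\ge a\id$, where $a-\kappa=\eps/a$. Let $z_\eps=\log v+f_\eps$. By Theorem \ref{key},
\[
\int v^2|\nabla^2z_\eps|^2\le\int v^2\Big(2\eps\langle x,\nabla z_\eps\rangle-\frac{2\eps}a|\nabla z_\eps|^2\Big)\le\frac{\eps a}2\int|x|^2v^2.
\]
The right side tends to $0$ with $\eps$. On the other hand,
\[
\nabla^2\log v=\nabla^2z_\eps-\nabla^2f_\eps\le\big(|\nabla^2z_\eps|-\kappa\big)\id.
\]
Letting $\eps\to0$ gives $\nabla^2\log v\le-\kappa\id$ almost everywhere, and hence everywhere.
\end{proof}

The equality case is described by a splitting lemma.

\begin{lemma}\label{split}
Let $u=e^{-f}$ be a positive solution. Suppose that $(\nabla^2f)\,a=\kappa a$ in $\Omega$ for a fixed vector $a\ne0$. Then $a\in E$. In coordinates $(x_1,x')$ with $a$ along the $x_1$-axis,
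\[
f=\tfrac\kappa2(x_1-c)^2+g(x').
\]
\end{lemma}

\begin{proof}
The hypothesis says that $\dd_1f=\kappa(x_1-c)$ for some constant $c$. This gives the formula, because $\Omega$ is convex. So $f$ stays bounded on bounded segments parallel to $a$. As $f\to\infty$ at $\dd\Omega$, every line parallel to $a$ which meets $\Omega$ lies in $\Omega$. By \eqref{feq}, $V=|\nabla g|^2-\Delta g-2\kappa g-\kappa$, which does not depend on $x_1$.
\end{proof}

\begin{proof}[Proof of uniqueness and existence in Theorem \ref{main1}]
Let $u=e^{-f}$ and $v$ be positive solutions. By \eqref{hess} we may apply Theorem \ref{key} with $\eps=0$, and both terms on the left of \eqref{keyineq} are nonnegative. Hence both vanish. So $\log(v/u)=\kappa\langle a,x\rangle+b$ for some $a\in\R^n$ and $b\in\R$, and $(\nabla^2f)\,a=\kappa a$. By Lemma \ref{split}, $a\in E$ and $v$ is a constant multiple of $u(\cdot-a)$. This is also true if $a=0$. Both functions solve \eqref{eq}, so the constant is $1$.

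Now suppose that $(\Omega,V)$ is confining, and let $k=\dim E$. Then $\Omega=\Omega'\times E$, and $V$ is a function on $\Omega'$ with bounded sublevel sets. Proposition \ref{iter} with $\eps=0$ gives a positive solution $u'$ on $\Omega'$ (a constant if $k=n$). Then
\begin{equation}\label{product}
u(x',x'')=u'(x')\,e^{k/2-\kappa|x''|^2/2}
\end{equation}
is a positive solution on $\Omega$.
\end{proof}

\section{Gap comparison}

Let $u=e^{-f}$ be a positive solution. By \eqref{hess}, the potential $V+2\kappa f$ of $H_u$ grows at least quadratically, so the spectrum is discrete. By Lemma \ref{decay}, $u$ is the first eigenfunction. We first give two estimates which use only a lower bound on $\nabla^2f$.

\begin{proposition}\label{pointgap}
Suppose that $\nabla^2f\ge h\id$ with $h\ge\kappa$, and let $\phi=u/\|u\|_2$.

(i) $\Gamma(u)\ge2h$, and the kernel of $H_u-2\kappa$ is $\{\dd_au:a\in E\}$.

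(ii) $\E(\phi)=\kappa\log\|u\|_2^2$, and every $\psi\in\mathcal H$ with $\|\psi\|_2=1$ satisfies
\begin{equation}\label{LSI}
\E(\psi)\ge\E(\phi)+(h-\kappa)\int\psi^2\log\frac{\psi^2}{\phi^2}.
\end{equation}
In particular $e(\Omega,V)=\E(\phi)$.
\end{proposition}

\begin{proof}
For $\psi\in C_c^\infty(\Omega)$ we have
\begin{equation}\label{gsr}
\int\psi\,H_u\psi=\int u^2\Big|\nabla\frac\psi u\Big|^2.
\end{equation}

(i) Let $H_u\psi=\lambda\psi$ with $\lambda>0$. By \eqref{gsr} and closure, $w=\psi/u$ lies in $H^1(\mu)$, and $-Lw=\lambda w$. Thus $\int(Lw)^2d\mu=\lambda\int|\nabla w|^2d\mu$, and Lemma \ref{bochner}(ii) gives
\[
\int\Big(|\nabla^2w|^2+2\nabla^2f(\nabla w,\nabla w)\Big)d\mu\le\lambda\int|\nabla w|^2d\mu.
\]
So $\lambda\ge2h$. If $\lambda=2\kappa$, then $\nabla w$ is a constant vector $a$ with $(\nabla^2f)\,a=\kappa a$. By Lemma \ref{split}, $a\in E$. Also $2\kappa w=-Lw=2\dd_af$, so $\psi=-\dd_au/\kappa$. Conversely, by uniqueness $u$ is a translate of a function of the form \eqref{product}. So $\dd_au$ lies in the kernel for each $a\in E$.

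(ii) Multiplying \eqref{eq} by $u$ gives the value of $\E(\phi)$. Let $\psi\in C_c^\infty(\Omega)$ be normalized and let $w=\psi/\phi$. By \eqref{gsr},
\[
\E(\psi)-\E(\phi)=\int|\nabla w|^2\phi^2-\kappa\int w^2\log w^2\,\phi^2.
\]
The probability measure $\phi^2dx$ on the convex set $\Omega$ satisfies $\nabla^2(-\log\phi^2)\ge2h\id$. So the Bakry--\'Emery inequality \cite{BE,BoL} gives
\[
h\int w^2\log w^2\,\phi^2\le\int|\nabla w|^2\phi^2,
\]
and \eqref{LSI} follows. It extends to $\mathcal H$ because $C_c^\infty(\Omega)$ is dense, $\E$ is continuous, and relative entropy is lower semicontinuous.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main1}]
The statements about $H_u-2\kappa$ follow from Proposition \ref{pointgap}(i) with $h=\kappa$. It remains to show that a positive solution $u$ can exist only in the confining case.

If $(\Omega,V)$ is not confining, some sublevel set in $E^\perp$ has a recession direction $a\ne0$. By \cite[Theorem 8.7]{Rock}, applied to the closure of $V$, we have $\Omega+ta\subset\Omega$ and $V(x+ta)\le V(x)$ for all $x\in\Omega$ and $t\ge0$. Let $\phi=u/\|u\|_2$, and extend $\phi_t=\phi(\cdot-ta)$ by zero to $\Omega$. Then $\phi_t\in\mathcal H$ and $\E(\phi_t)\le\E(\phi)$. By Proposition \ref{pointgap}(ii), equality holds. Hence $V(x+ta)=V(x)$ on $\Omega$, and $\phi_t$ is a minimizer.

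A multiple of $\phi_t$ is therefore a bounded nonnegative weak solution of \eqref{eq} in all of $\Omega$. Since $\int_0ds/(s\sqrt{|\log s|})=\infty$, V\'azquez's strong maximum principle \cite{Vazquez} gives $\phi_t>0$ in $\Omega$. So $\Omega+ta=\Omega$ for all $t\ge0$. This means that $a\in E$, contradicting $a\in E^\perp\setminus\{0\}$.
\end{proof}

For the rest of this section $\Omega$ has diameter $D<\infty$.

\begin{definition}
An even function $\bar g\in C^1(-\frac D2,\frac D2)$ is a \emph{modulus of convexity} for $g\in C^1(\Omega)$ if for all $x\ne y$ in $\Omega$,
\[
\Big\langle\nabla g(y)-\nabla g(x),\frac{y-x}{|y-x|}\Big\rangle\ge2\bar g'\Big(\frac{|y-x|}2\Big).
\]
\end{definition}

We use the linear theory in the following form \cite[Theorems 1.3 and 1.5]{AC}.

\begin{theorem}[Andrews--Clutterbuck]\label{ACthm}
Let $V$ be convex, and let the convex function $\bar W$ be a modulus of convexity for $W\in C^1(\Omega)$. Let $e^{-g}$ and $e^{-\bar g}$ be the first Dirichlet eigenfunctions of $-\Delta+V+W$ on $\Omega$ and of $-\frac{d^2}{ds^2}+\bar W$ on $(-\frac D2,\frac D2)$. Then $\bar g$ is a modulus of convexity for $g$, and the gap of the first operator is at least the gap of the second.
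\end{theorem}

In \cite{AC} the domain is smooth and strictly convex, and the potentials are regular up to the boundary. To get the form above, apply that result on an exhaustion by such domains, with mollified potentials. Mollification preserves a modulus of convexity. In the limit the eigenvalues converge, and the first eigenfunctions converge in $C^1_{loc}$.

\begin{proof}[Proof of \eqref{twopoint} and of Theorem \ref{main2}]
Run the iteration of Proposition \ref{iter} on $(-\frac D2,\frac D2)$ with $V=0$ and $\eps=0$. Call the iterates $e^{-\bar f_j}$. They are even, and the $\bar f_j$ are convex. By \eqref{hess}, $\bar f_0=\frac\kappa2s^2+\mathrm{const}$ is a modulus of convexity for $f=-\log u$.

Suppose that $\bar f_j$ is a modulus of convexity for $f$. The function $e^{-f}$ is itself the first eigenfunction of $-\Delta+V+2\kappa f$. So Theorem \ref{ACthm}, with $W=2\kappa f$ and $\bar W=2\kappa\bar f_j$, shows that $\bar f_{j+1}$ is a modulus of convexity for $f$. Thus every $\bar f_j$ is one. By Proposition \ref{iter} and Lemma \ref{model}, a subsequence of $\bar f_j'$ converges to $\bar f'$. This proves \eqref{twopoint}.

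Theorem \ref{ACthm} with $\bar W=2\kappa\bar f$ now gives $\Gamma(u)\ge\bar\Gamma(D,\kappa)$. The same theorem on the interval, with $\bar W=0$, gives $\bar\Gamma\ge3\pi^2/D^2$. Lemma \ref{model} and Proposition \ref{pointgap}(i) give
\[
\bar\Gamma\ge2\kappa+2\delta\ge2\kappa+8D^{-2}e^{-1-\kappa D^2/4}.
\]
This proves \eqref{gap}.

For sharpness, take $V=0$ and
\[
\Omega=(-\tfrac l2,\tfrac l2)\times(-\tfrac\eta2,\tfrac\eta2)^{n-1},\qquad l^2+(n-1)\eta^2=D^2.
\]
The product of the $1$-dimensional solutions solves \eqref{eq}, and the variables separate in $H_u$. Hence $\Gamma(u)\le\bar\Gamma(l,\kappa)$. By Lemma \ref{model} this tends to $\bar\Gamma(D,\kappa)$ as $\eta\to0$.
\end{proof}

Letting $y\to x$ in \eqref{twopoint} gives $\nabla^2f\ge(\kappa+\delta)\id$. So Proposition \ref{pointgap}(ii) yields a stable form of the sharp logarithmic Sobolev inequality on $\Omega$.

\begin{corollary}
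Let $\Omega$ have diameter $D<\infty$ and let $\phi=u/\|u\|_2$. Every $\psi\in\mathcal H$ with $\|\psi\|_2=1$ satisfies
\[
\E(\psi)\ge e(\Omega,V)+\frac4{D^2}\,e^{-1-\kappa D^2/4}\int\psi^2\log\frac{\psi^2}{\phi^2}.
\]
In particular $\pm\phi$ are the only minimizers.
\end{corollary}

\section{The Brunn--Minkowski inequality}

We compare solutions at points where their logarithms have the same gradient, as in the method of infimal convolution \cite{Colesanti}. The resulting computation is close to the transport proof of the logarithmic Sobolev inequality \cite{CE}. We first treat regular potentials on $\R^n$.

\begin{lemma}\label{upperhess}
Let $\Omega=\R^n$ and $2\eps\id\le\nabla^2V\le2\Lambda\id$ with $\eps>0$. Then the positive solution $e^{-f}$ satisfies $\nabla^2f\le b\id$, where $b>\kappa$ solves $b^2-\kappa b=\Lambda$.
\end{lemma}

\begin{proof}
By uniqueness, it suffices to prove the bound for the iterates $f_j$ of Proposition \ref{iter}. It holds for $f_0$. If it holds for $f_j$, then $P=b^2|x|^2-V-2\kappa f_j$ is convex. By the Feynman--Kac formula, $e^{b|x|^2/2-f_{j+1}(x)}$ is the limit as $T\to\infty$ of positive multiples of
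\[
\mathbb E\exp\int_0^TP(X^x_s)\,ds,
\]
where $X^x_s=e^{-2bs}x+X^0_s$ is the Ornstein--Uhlenbeck process with generator $\Delta-2b\langle x,\nabla\rangle$. These functions are log-convex in $x$ by H\"older's inequality. So $\nabla^2f_{j+1}\le b\id$.
\end{proof}

\begin{proposition}\label{BMpot}
Let $V_0,V_1,V$ be as in Lemma \ref{upperhess}, and suppose that
\begin{equation}\label{Vconv}
V((1-t)x+ty)\le(1-t)V_0(x)+tV_1(y)\qquad\text{for all }x,y\in\R^n.
\end{equation}
Then $e(\R^n,V)\le(1-t)\,e(\R^n,V_0)+t\,e(\R^n,V_1)$.
\end{proposition}

\begin{proof}
Write $e_0,e_1,e_*$ for the three minima and $e^{-f_0},e^{-f_1},e^{-f}$ for the $L^2$-normalized solutions. Then
\begin{equation}\label{normeq}
e_*=\Delta f-|\nabla f|^2+V+2\kappa f,
\end{equation}
and similarly for $f_0$ and $f_1$. Let $d\mu=e^{-2f}dx$ and $A=\nabla^2f$. All three Hessians lie between $\kappa\id$ and a constant multiple of $\id$. So $T_i=(\nabla f_i)^{-1}\circ\nabla f$ is a bi-Lipschitz $C^1$ diffeomorphism of $\R^n$, with
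\[
\nabla T_i=A_i^{-1}A,\qquad A_i=(\nabla^2f_i)\circ T_i.
\]
All integrals below converge because $\mu$ has Gaussian decay.

Subtract \eqref{normeq} at $x$ from the equation for $f_i$ at $T_i(x)$. The gradient terms cancel, and
\[
e_i-e_*=\tr(A_i-A)+V_i\circ T_i-V+2\kappa(f_i\circ T_i-f).
\]
Since $\int e^{-2f_i\circ T_i}\det\nabla T_i\,dx=1$, Jensen's inequality gives
\[
2\int(f_i\circ T_i-f)\,d\mu\ge\int\log\det\nabla T_i\,d\mu.
\]
Put $t_0=1-t$, $t_1=t$ and $X=t_0T_0+t_1T_1-x$. By \eqref{Vconv} and the convexity of $V$,
\[
\sum_it_i\,V_i\circ T_i-V\ge\langle\nabla V,X\rangle.
\]
Differentiating \eqref{normeq} gives $\diver\big(e^{-2f}(A-\kappa\id)\big)=-e^{-2f}\nabla V$ in the sense of distributions. Hence
\[
\int\langle\nabla V,X\rangle\,d\mu=\int\tr\big((A-\kappa\id)\nabla X\big)\,d\mu.
\]
Combining these, $t_0e_0+t_1e_1-e_*\ge\sum_it_i\int\Phi_i\,d\mu$, where
\[
\Phi_i=\tr(A_i-A)+\kappa\log\det(A_i^{-1}A)+\tr\big((A-\kappa\id)(A_i^{-1}A-\id)\big).
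\]
In terms of the positive definite matrix $S=A^{1/2}A_i^{-1}A^{1/2}$,
\[
\Phi_i=\tr\big((A-\kappa\id)(S+S^{-1}-2\id)\big)+\kappa\tr\big(S^{-1}-\id+\log S\big).
\]
The first term is nonnegative by \eqref{hess}. The second is nonnegative because $\log s\ge1-1/s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{BM}]
For a bounded convex domain $\Omega$ and $R\ge1$, let
\[
V_\Omega^R=R\dist(x,\Omega)^2+R^{-1}|x|^2.
\]
The potentials associated with $\Omega_0,\Omega_1,\Omega_t$ satisfy the hypotheses of Proposition \ref{BMpot}. So it is enough to show that $e(\R^n,V_\Omega^R)\to e(\Omega,0)$ as $R\to\infty$.

Testing with the minimizer on $\Omega$ gives $e(\R^n,V^R_\Omega)\le e(\Omega,0)+C/R$. By the logarithmic Sobolev inequality, the minimizers $\phi_R$ on $\R^n$ then satisfy
\[
\int|\nabla\phi_R|^2+R\int\dist(x,\Omega)^2\phi_R^2\le C.
\]
A subsequence converges in $L^2$, and weakly in $H^1$, to a normalized function which vanishes outside $\overline\Omega$. This function lies in $H^1_0(\Omega)$ because $\Omega$ is convex. The integrals $\int\phi_R^2\log\phi_R^2$ converge, since the $H^1$ norms and the second moments are bounded. Hence $\liminf e(\R^n,V_\Omega^R)\ge e(\Omega,0)$.
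\end{proof}

\end{document}
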